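\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Op}{\operatorname{Op}}

\begin{document}

\title[Nodal sets on negatively curved surfaces]{On the nodal sets of eigenfunctions on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain and Rudnick showed that a curved hypersurface in a flat torus is nodal for only finitely many eigenvalues, and raised the same question for other manifolds. We answer it for closed curves of nowhere vanishing curvature on an arbitrary smooth compact surface of negative curvature. More precisely, every normalized eigenfunction of large frequency $\lambda$ has $L^2$-norm at least $\lambda^{-30}$ on such a curve. No analyticity, symmetry or genericity is assumed, and there is no exceptional subsequence.

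An eigenfunction which is small on the curve is almost invariant under the billiard along it. Near the invariant circles of this billiard, its frequencies then correspond to lattice points close to a plane curve, and there are too few of these. The main difficulty is that the eigenfunction might live in the resonant zones between the circles. We exclude this by an iteration which rests on a count of rational points near a second plane curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

Let $M$ be a compact connected $C^\infty$ Riemannian surface without boundary, and let $\varphi_\lambda$ denote an eigenfunction of the Laplacian,
$$-\Delta\varphi_\lambda=\lambda^2\varphi_\lambda,\qquad \|\varphi_\lambda\|_{L^2(M)}=1 .$$
We fix a curve $\Sigma\subset M$ and ask how small $\varphi_\lambda$ can be on $\Sigma$ when $\lambda$ is large, and in particular whether it can vanish there.

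On the standard flat torus, Bourgain and Rudnick \cite{BR1} proved that only segments of closed geodesics are nodal for arbitrarily large $\lambda$. For curves of nowhere vanishing curvature they have the uniform bound \cite{BR2}
\begin{equation}\label{eq:uniform}
\|\varphi_\lambda\|_{L^2(\Sigma)}\geq c_\Sigma>0,\qquad \lambda\geq\lambda_\Sigma .
\end{equation}
In \cite[\S 1.4]{BR1} they ask what happens on other manifolds. Some hypothesis on the geometry is needed: Wu and Xiao \cite{WX} recently constructed integrable metrics on the torus for which a closed non-geodesic curve is a nodal component of infinitely many eigenfunctions.

\subsection{Negative curvature}
We treat the opposite, chaotic, situation. Throughout, $\Sigma$ is a smooth closed immersed curve whose geodesic curvature is nowhere zero. For instance, $\Sigma$ may be any small geodesic circle.

\begin{theorem}\label{thm:nodal}
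Suppose that $M$ has negative curvature, or more generally that its geodesic flow is Anosov. Then only finitely many linearly independent eigenfunctions vanish on $\Sigma$.
\end{theorem}

This follows from a polynomial lower bound, which is valid for quasimodes as well.

\begin{theorem}\label{thm:main}
Under the same hypothesis there is $\lambda_\Sigma$ such that for all $\lambda\geq\lambda_\Sigma$ and $u\in C^\infty(M)$,
\begin{equation}\label{eq:main}
\|u\|_{L^2(M)}\leq\lambda^{30}\left(\|u\|_{L^2(\Sigma)}+\|(\Delta+\lambda^2)u\|_{L^2(M)}\right).
\end{equation}
In particular, every eigenfunction with $\lambda\geq\lambda_\Sigma$ satisfies
$$\|\varphi_\lambda\|_{L^2(\Sigma)}\geq\lambda^{-30}.$$
\end{theorem}

Since $|\nabla\varphi_\lambda|\ll\lambda^{3/2}$, it follows that for large $\lambda$ the nodal set cannot even pass within $\lambda^{-32}$ of every point of $\Sigma$. (We write $A\ll B$ for $A=O(B)$, and $A\asymp B$ when $A\ll B\ll A$.)

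The earlier results in negative curvature that we know of either allow exceptional eigenfunctions or concern special curves. The quantum ergodic restriction theorems of Toth and Zelditch \cite{TZ1} and Dyatlov and Zworski \cite{DZ} give \eqref{eq:uniform} along a subsequence of density one, for curves satisfying an asymmetry condition; see also \cite{TZ2}. They say nothing about a sparse sequence. For geodesic circles and closed horocycles in constant curvature, Jung \cite{Jung} obtained lower bounds of size $e^{-C\lambda}$. For Hecke--Maass forms and closed horocycles on the modular surface, Ghosh, Reznikov and Sarnak \cite{GRS} obtained $\lambda^{-\epsilon}$. Finally, Dyatlov and Jin \cite{DJ} and Dyatlov, Jin and Nonnenmacher \cite{DJN} bound all eigenfunctions from below on \emph{open} sets. Their theorem is one of our tools. By itself it gives no information on $\varphi_\lambda|_\Sigma$, because the waves crossing $\Sigma$ from its two sides may cancel.

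\subsection{General surfaces}
Most of the argument makes no use of the curvature of $M$. Parametrize $\Sigma$ by arc length, $s\mapsto\gamma(s)$. By a \emph{transversal bitangent} we mean a geodesic segment of positive length whose initial and final velocities are both of the form $\gamma'(s)$, and whose endpoints are not conjugate along it. Let $\Op$ denote semiclassical quantization with parameter $1/\lambda$.

\begin{theorem}\label{thm:general}
Let $M$ be any compact smooth surface, and suppose that $\Sigma$ has a transversal bitangent. Then there is $a\in C_c^\infty(T^*M)$, not identically zero on the unit cosphere bundle, with the following property. If $\lambda$ is large and
\begin{equation}\label{eq:hyp}
\|u\|_{L^2(M)}=1,\qquad \|u\|_{L^2(\Sigma)}+\|(\Delta+\lambda^2)u\|_{L^2(M)}\ll\lambda^{-30},
\end{equation}
then $\|\Op(a)u\|_{L^2(M)}\ll\lambda^{-1/100}$.
\end{theorem}

This plays the part of \cite[Theorem 1.3]{BR1}, according to which a toral eigenfunction vanishing on $\Sigma$ is negligible in a fixed cap of directions. That result is proved by holomorphic continuation, which is not available here.

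\subsection{About the proofs}
If $u$ is small on $\Sigma$, then the waves which arrive at $\Sigma$ determine those which leave it. They are described by a single function $f$ on the circle, which is almost invariant under the quantized billiard map $B$. As $u$ solves the equation on all of $M$, the function $f$ is also almost invariant under a second map $G$, obtained by following the geodesics near a bitangent.

Near the tangential directions, $B$ has a Cantor family of invariant circles. Close to these circles, the frequencies of $f$ must obey two quantization conditions, one from the reflection and one from the closedness of $\Sigma$. They thus give lattice points near a plane curve, and there are only $O(\lambda^{2/5})$ of them (\S\ref{sec:freq}). The map $G$ carries the circles across one another, and since $2/5<1/2$, the function $f$ can have almost no mass at the crossings.

This argument applies only within a distance $\lambda^{-c}$ of the Cantor family. Nothing prevents $f$, a priori, from living entirely in the resonant zones between the circles, where we have no normal form. The remedy is to use $B$ and $G$ alternately. An orbit of $B$ at distance $\delta$ from the Cantor family is close to an arithmetic progression. Its image under $G$ can avoid the $\delta^2$-neighborhood of the family only if a function resembling $\sqrt x$ takes nearly rational values along the progression. We show that this fails for a fixed proportion of the orbit (\S\ref{sec:geom}). So mass passes from scale $\delta$ to scale $\delta^2$ at the price of a constant factor, and it reaches the scale $\lambda^{-c}$ after $O(\log\log\lambda)$ steps (\S\ref{sec:proof}).

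Both counting arguments (\S\ref{sec:arith}) are instances of the determinant method of Bombieri and Pila \cite{BP}; for rational points near curves compare Huxley \cite{Hux}. The invariant circles and the quasimodes attached to them go back to Lazutkin \cite{Laz} and Colin de Verdi\`ere \cite{CdV}.

\subsection{What is not proved}
We have not optimized the exponent $30$. We expect the uniform bound \eqref{eq:uniform} to hold in the setting of Theorem~\ref{thm:main}, but our method does not reach it. The proof uses both that $\Sigma$ is closed and that its curvature has no zeros. It does not apply to open arcs, or in higher dimension.

\section{Lattice points and rational points near curves}\label{sec:arith}

\begin{lemma}\label{lem:det}
Let $F_1,\dots,F_n$ be real functions on an interval, with $C^n$-norms at most $C$ and with Wronskian at least $1/C$ in absolute value. There is $c=c(n,C)>0$ with the following property. Suppose that $t_1<\dots<t_n\leq t_1+c$ are points of the interval with gaps at least $d$, and that $|y_{ij}-F_i(t_j)|\leq c\,d^{n-1}$. Then
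$$|\det(y_{ij})|\asymp_{n,C}\prod_{i<j}(t_j-t_i).$$
\end{lemma}

\begin{proof}
The quotient of the determinant by the product is the determinant whose $(i,j)$ entry is the divided difference of $y_{i1},\dots,y_{ij}$ at the nodes $t_1,\dots,t_j$. This entry is $F_i^{(j-1)}(t_1)/(j-1)!+O_{n,C}(c)$.
\end{proof}

For a function $\psi(t)$, let $W_{k,l}(\psi)$ be the Wronskian of the $kl$ functions
$$t^i\psi(t)^j,\qquad 0\leq i<k,\quad 0\leq j<l .$$
It is unchanged when a constant is added to $\psi$, and its non-vanishing is preserved by affine changes of $t$ and of $\psi$. Distinct powers of $t$ have nonzero Wronskian on $t>0$. Hence
\begin{equation}\label{eq:model}
W_{3,8}(t^{3/2})\neq0,\qquad W_{7,2}(t^{1/2})\neq0\qquad(t>0).
\end{equation}
In the next two statements, ``small'' and ``large'' depend only on the implied constants in the hypotheses.

\begin{proposition}\label{prop:lattice}
Let $h$ be small, and let $\Phi$ be a real function on an interval $Y\subset[0,1]$ of length $h^{2/5}$, with $\|\Phi\|_{C^{24}}\ll1$ and $|W_{3,8}(\Phi)|\gg1$. Then at most $23$ integers $m$ satisfy
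$$hm\in Y,\qquad \dist(\Phi(hm),h\Z)\ll h^{24}.$$
\end{proposition}

\begin{proof}
Suppose that there are $24$ of them, and write $\Phi(hm)=hk_m+O(h^{24})$ with $k_m\in\Z$. Form the determinant of the numbers $(hm)^i(hk_m)^j$, $i<3$, $j<8$. The degrees $i+j$ add up to $108$, so it belongs to $h^{108}\Z$. By Lemma~\ref{lem:det} with $d=h$, it is nonzero and of size $O(h^{276\cdot 2/5})=O(h^{110})$. This is impossible.
\end{proof}

\begin{proposition}\label{prop:rational}
Let $\psi$ be a real function on an interval $Y$ of length $|Y|\asymp1$, with $\|\psi\|_{C^{14}}\ll1$, $|\psi'|\gg1$ and $|W_{7,2}(\psi)|\gg1$. Let $Q$ be large and $q\gg Q$. Then any coset of $q^{-1}\Z$ contains at most $q|Y|/4$ points $x\in Y$ such that
\begin{equation}\label{eq:nearrational}
\left|\psi(x)-\frac ab\right|\ll Q^{-100}\quad\text{for some integers $a,b$ with } 1\leq b\leq Q^3 .
\end{equation}
\end{proposition}

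\begin{proof}
The set \eqref{eq:nearrational} consists of $O(Q^6)$ intervals of length $O(Q^{-100})$. If $q>Q^7$, they contain $o(q)$ points of the coset.

Let $q\leq Q^7$. It suffices to show that at most $13$ out of any $100$ consecutive points satisfy \eqref{eq:nearrational}. Suppose that $x_1<\dots<x_{14}$ do, with fractions $a_l/b_l$. Consider the determinant of the numbers $(x_l-x_1)^i(a_l/b_l)^j$, $i<7$, $j<2$. As $Q^{-100}=o(q^{-13})$, Lemma~\ref{lem:det} shows that its absolute value is $\asymp q^{-91}$. It becomes an integer after multiplication by $q^{42}b_1\cdots b_{14}\leq q^{42}Q^{42}$. Hence $q^{49}\ll Q^{42}$, contrary to $q\gg Q$.
\end{proof}

\section{The billiard and a bitangent}\label{sec:geom}

Rescaling the metric does not affect Theorem~\ref{thm:general}, so we assume that $\Sigma$ has length one, and $s\in\TT=\R/\Z$. Let $n(s)$ be the unit normal towards which $\Sigma$ bends, and let $\kappa(s)>0$ be the curvature. We use Fermi coordinates $(s,y)$ on a collar $\TT\times(-y_0,y_0)$ immersed in $M$, and we identify vectors with covectors. Above a point $z=(s,\sigma)\in T^*\TT$ with $|\sigma|<1$ lie the two unit vectors
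$$v^\pm(z)=\sigma\gamma'(s)\pm\sqrt{1-\sigma^2}\,n(s).$$

\subsection{Invariant circles}
Write $\sigma=\cos\theta$ with $\theta>0$ small. At time $r$ along the geodesic issuing from $v^+(z)$ we have
$$y/r=\theta-\kappa(s)r/2+O(\theta^2+r^2).$$
So this geodesic returns to $y=0$ after a short time, with a velocity $v^-(Bz)$. This defines the billiard map $B$. It is exact symplectic. By the implicit function theorem it is smooth in $(s,\theta)$ up to $\theta=0$, and
\begin{equation}\label{eq:B}
B:(s,\theta)\mapsto\left(s+2\theta/\kappa(s)+O(\theta^2),\ \theta+O(\theta^2)\right).
\end{equation}

For $\alpha>0$ put
$$\mathcal D(\alpha)=\{\omega\in\R:\ |\omega-a/b|\geq\alpha b^{-300}\ \text{ for all } a\in\Z,\ b\geq1\}.$$
We need the KAM theorem for small twist maps, with smooth dependence on the rotation number in the sense of Whitney. See \cite{Laz,Pos,Shang}, and \cite{KP} for billiards.

\begin{theorem}[KAM]\label{thm:KAM}
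Let $B_\epsilon$ be smooth exact symplectic maps, defined on a fixed neighborhood of an annulus $\TT\times[t_1,t_2]$, such that
$$B_\epsilon(x,t)=(x+\epsilon\varpi_\epsilon(t),t)+O(\epsilon^N)\quad\text{in $C^N$, for every $N$.}$$
Suppose that the functions $\varpi_\epsilon$ are bounded in $C^\infty$ and that $|\varpi_\epsilon'|\gg1$. Then for small $\epsilon$ there is a $C^\infty$ change of variables, tending to the identity in $C^{40}$, after which $B_\epsilon(x,t)=(x+\epsilon\varpi_\epsilon(t),t)$ whenever $t\in[t_1,t_2]$ and $\epsilon\varpi_\epsilon(t)\in\mathcal D(\epsilon^3)$.
\end{theorem}

We put its well-known consequence for $B$ in the form that we need. A function is called \emph{flat} on a set if it vanishes there together with all its derivatives.

\begin{lemma}\label{lem:coord}
For small $\epsilon$ there are symplectic coordinates $(x,I)$, $x\in\TT$, and a smooth function $\omega(I)$, with the following properties. Write
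$$\sigma=1-\epsilon^2w,\qquad I=1-\epsilon^2t .$$
\begin{enumerate}
\item[(i)] The coordinates are defined for $1/2\leq t\leq7$. The curves $I=\mathrm{const}$ are graphs over $\TT$, and $I=\oint\sigma\,ds$ on each of them.
\item[(ii)] There are a diffeomorphism $x_0$ of $\TT$ and a constant $c_0>0$ such that, in $C^{30}$ as $\epsilon\to0$, the map $(s,w)\mapsto(x,t)$ tends to $(x_0(s),w/x_0'(s))$, and $\omega/\epsilon$ tends to $c_0\sqrt t$.
\item[(iii)] The difference $B(x,I)-(x+\omega(I),I)$ is flat on $\TT\times K$, where
$$K=\{I:\ 2\leq t\leq5,\ \omega(I)\in\mathcal D(\epsilon^2)\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
In the variables $(s,w)$, on any compact subset of $\{w>0\}$, the map $B$ depends smoothly on $\epsilon\geq0$ and is the identity at $\epsilon=0$. Being exact, it agrees to all orders in $\epsilon$ with the time-$\epsilon$ map of a Hamiltonian $H_0+\epsilon H_1+\cdots$. By \eqref{eq:B}, $H_0$ is a nonzero multiple of $w^{3/2}/\kappa(s)$. Its action-angle variables are $(x_0(s),w/x_0'(s))$, with $x_0'$ proportional to $\kappa^{2/3}$, and its frequency is $c_0\sqrt t$.

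Apply Theorem~\ref{thm:KAM} in the action-angle variables of the full Hamiltonian. We get a smooth foliation by graphs, labelled by $\omega$, in which the leaves with $\omega\in\mathcal D(\epsilon^3)$ are invariant and have rotation number $\omega$. Let $(x,I)$ be the action-angle variables of this foliation. That is, the leaves are written as $\sigma=\partial_sS(s,I)$, with $S(0,I)=0$ and $S(1,I)=I$, and $x=\partial_IS$. This gives (i) and (ii).

Each point of $\mathcal D(\alpha)$ is an accumulation point of $\mathcal D(\alpha/4)$. Indeed, consider the intervals excluded from $\mathcal D(\alpha/4)$ which come within a small distance $r$ of the point. At most one has reduced denominator below $r^{-1/2}/2$, and it lies on one side of the point. The others have total length $o(r)$. It follows that $B$ preserves $dI$ along the leaves with $\omega\in\mathcal D(4\epsilon^3)$. It therefore preserves $dx$ on those leaves, and acts on them as the rotation by $\omega$. These leaves accumulate at each circle of $\TT\times K$, which gives (iii).
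\end{proof}

Let $J=\{I:1\leq t\leq6\}$ and $\cA=\TT\times J$. We write $I(z)$ for the action of a point $z$.

\subsection{The return along a bitangent}

\begin{lemma}\label{lem:G}
Suppose that $\Sigma$ has a transversal bitangent. There is $\beta\neq0$ such that for small $\epsilon$ the following holds. There is a region
$$D=\{(x,I):\ I\in J,\ x\in D_I\},\qquad D_I=\{x_I+\beta\epsilon^2\zeta:\ 3\leq\zeta\leq4\},$$
with $x_I$ smooth in $I$, and a symplectic diffeomorphism $G$ defined near $D$, such that the geodesic flow carries $v^+(z)$ to $v^+(Gz)$. Moreover the $t$-coordinate of $G(x_I+\beta\epsilon^2\zeta,I)$ tends to $\zeta$ in $C^{30}([3,4])$ as $\epsilon\to0$, uniformly in $I$.
\end{lemma}

\begin{proof}
Let the bitangent run from $\gamma'(s_0)$ to $\gamma'(s_1)$ in time $T$. Along it, $y$ has a nondegenerate local maximum at time $T$, with value $0$ and second derivative $-\kappa(s_1)$. For a unit vector $v$ near $\gamma'(s_0)$, let $d(v)$ be the corresponding local maximum of $y$ along the geodesic of $v$. This is a smooth function of $v$.

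The variation $s\mapsto\gamma'(s)$ produces a Jacobi field whose normal component starts with value $0$ and derivative $\kappa(s_0)$. This component is nonzero at time $T$, since the endpoints are not conjugate. Therefore $d(\gamma'(s))$ has a simple zero at $s_0$.

If $d(v)>0$ is small, the geodesic of $v$ enters $\{y>0\}$ near $\gamma(s_1)$, with a velocity $v^+(s',\cos\theta')$. By the Morse lemma, $s'$ and $\theta'/\sqrt d$ are smooth functions of $(v,\sqrt d)$, and they equal $s_1$ and $\sqrt{2\kappa(s_1)}$ at $(\gamma'(s_0),0)$. For $v=v^+(z)$ we put $Gz=(s',\cos\theta')$. As a Poincar\'e map, $G$ is a symplectic diffeomorphism onto its image.

By Lemma~\ref{lem:coord}(ii), the function $x\mapsto d(v^+(x,I))$ tends to $d(\gamma'(x_0^{-1}(x)))$ in $C^{30}$. It thus has a simple zero $x_I$ near $x_0(s_0)$, and
$$\epsilon^{-2}d(v^+(x_I+\beta\epsilon^2\zeta,I))\to\alpha\beta\zeta$$
in $C^{30}$, with a constant $\alpha\neq0$. If $\alpha\beta>0$, the $(s,w)$-coordinates of the image therefore tend to $(s_1,\kappa(s_1)\alpha\beta\zeta)$. It remains to take $\beta=x_0'(s_1)/(\alpha\kappa(s_1))$.
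\end{proof}

Define
$$\psi_I(x)=\omega\big(I(G(x,I))\big),\qquad x\in D_I .$$
After rescaling, $\psi_I$ tends to $\sqrt\zeta$, and a primitive of $\omega$ tends to $t^{3/2}$. The range of $\psi_I$ has length $\asymp\epsilon$, while $[0,1]\setminus\mathcal D(\epsilon^2)$ has measure $O(\epsilon^2)$. In view of \eqref{eq:model}, we may \emph{fix $\epsilon$ once and for all}, so small that $K\neq\emptyset$, that $G(D)\subset\{5/2<t<9/2\}$, and that for all $I\in J$
\begin{gather}
\omega'(I)\neq0,\qquad W_{3,8}\left({\textstyle\int}\omega\right)(I)\neq0, \label{eq:W1}\\
\psi_I'\neq0\quad\text{and}\quad W_{7,2}(\psi_I)\neq0\quad\text{on }D_I, \label{eq:W2}\\
|\{x\in D_I:\ \psi_I(x)\notin\mathcal D(\epsilon^2)\}|\leq\ell/8. \label{eq:gaps}
\end{gather}
Here $\ell=|\beta|\epsilon^2<1$ is the length of $D_I$. From now on, implied constants may depend on $\epsilon$.

\subsection{From scale $\delta$ to scale $\delta^2$}
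Let $K_\delta$ be the closed $\delta$-neighborhood of $K$. The crossings at scale $\delta$ form the set
\begin{equation}\label{eq:E}
E_\delta=\{z\in D:\ I(z)\in K_{2\delta},\ I(Gz)\in K_{\delta^2/2}\}.
\end{equation}
The point of the next proposition is that it has no exceptional orbits.

\begin{proposition}\label{prop:orbit}
Let $\delta$ be small and $L=\lfloor1/\delta\rfloor$. For every $(x,I)\in\TT\times K_\delta$, there are at least $\ell L/4$ integers $0\leq j<L$ such that $E_\delta$ contains the disc of radius $\delta^3$ around $(x+j\omega(I),I)$.
\end{proposition}

\begin{proof}
Put $Q=\delta^{-1/300}$. By Dirichlet's theorem there is a reduced fraction $p/q$ with $q\leq L$ and $|\omega(I)-p/q|\leq\delta/q$. As $\omega(I)$ is within $O(\delta)$ of $\mathcal D(\epsilon^2)$, we have $q\gg Q$.

At least half of $[0,L)$ is covered by disjoint blocks of $q$ consecutive integers. So it is enough to find $\ell q/2$ suitable values of $j$ in each block. As $j$ runs through a block, $x+j\omega(I)$ is within $\delta$ of a point $\tilde x_j$ which runs once through a coset of $q^{-1}\Z/\Z$. There are $\ell q+O(1)$ values of $j$ for which $\tilde x_j$ lies in $D_I$ at distance at least $2\delta$ from its ends. Call such a $j$ \emph{bad} if
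$$I\big(G(x+j\omega(I),I)\big)\notin K_{\delta^2/4}.$$
Those which are not bad have the required property.

If $j$ is bad, then an interval of length $\asymp\delta^2$ around $\psi_I(x+j\omega(I))$ is covered by the intervals $|\omega-a/b|<\epsilon^2b^{-300}$. Those with $b>Q^3$ cover a set of measure $O(Q^{-894})=o(\delta^2)$ in $[0,1]$. Hence
\begin{equation}\label{eq:bad}
\left|\psi_I(\tilde x_j)-\frac ab\right|<\epsilon^2b^{-300}+O(\delta)\qquad\text{for some } b\leq Q^3 .
\end{equation}
There are $O(Q^{2/3})$ relevant fractions with $b\leq Q^{1/3}$. By \eqref{eq:gaps}, and since $q\delta\leq1$, they account for at most $\ell q/8+O(Q^{2/3})$ values of $j$. For $b>Q^{1/3}$ the right side of \eqref{eq:bad} is $O(Q^{-100})$. By \eqref{eq:W2} and Proposition~\ref{prop:rational}, these fractions account for at most $\ell q/4$ values. This leaves at least $(5/8-o(1))\ell q$ values which are not bad.
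\end{proof}

\section{Reduction to the curve}\label{sec:reduction}

From here on $u$ satisfies \eqref{eq:hyp}. We set
$$h=\frac{2\pi}{\lambda},\qquad\rho=h^{9/20},\qquad e(x)=e^{2\pi ix},\qquad e_m(x)=e(mx).$$
Thus $e_m$ is microlocalized on the circle $I=hm$. We use the standard semiclassical calculus \cite{Zw}.

\subsection{Two invariances}
By a \emph{quantization} of a symplectic map $T$ we mean a semiclassical Fourier integral operator of order zero associated with $T$, with a classical symbol, whose principal symbol is the canonical half-density of the graph times a locally constant factor of modulus one. Products, adjoints and microlocal inverses of quantizations are again quantizations. For a compact set $Z$, we write $f\approx g$ \emph{on} $Z$ if $\|\Op(a)(f-g)\|_{L^2}\ll h^{28}$ for some fixed symbol $a$ which equals $1$ near $Z$.

\begin{proposition}\label{prop:f}
There are $f\in L^2(\TT)$ with $\|f\|\ll1$, and quantizations $U$ of $B$ and $V$ of $G$ in the coordinates $(x,I)$, such that
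\begin{equation}\label{eq:inv}
f\approx Uf\ \text{ on }B(\cA),\qquad f\approx Vf\ \text{ on }G(D).
\end{equation}
The operators do not depend on $u$. Moreover, for every nonzero $a_0\in C_c^\infty(\operatorname{int}\cA)$ there is $a\in C_c^\infty(T^*M)$, not identically zero on the unit cosphere bundle, such that
\begin{equation}\label{eq:energy}
\|\Op(a)u\|\ll\|\Op(a_0)f\|+h .
\end{equation}
\end{proposition}

\begin{proof}
This is the usual passage to a Poincar\'e section; compare \cite{SZ}. Let $P=-\lambda^{-2}\Delta-1$, so that $\|Pu\|\ll h^{32}$. We work over a fixed compact annulus in $\{|\sigma|<1\}$ which contains all the sets in question in its interior. There, for small $y$, the characteristic set of $P$ consists of two disjoint sheets, passing through $v^+$ and $v^-$. Near each sheet, $P$ is an elliptic operator times
\begin{equation}\label{eq:firstorder}
(i\lambda)^{-1}\partial_y-\Lambda_\pm(y).
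\end{equation}
Here $\Lambda_\pm(y)$ is a pseudodifferential operator in $s$ with real principal symbol, which equals $\pm\sqrt{1-\sigma^2}$ at $y=0$.

Let $u_\pm$ be microlocal cutoffs of $u$ to the two sheets. Let $f_\pm$ be the result of applying to $u_\pm|_{y=0}$ a multiplier which equals $(1-\sigma^2)^{1/4}$ on our annulus. By the energy estimate for \eqref{eq:firstorder}, $\|f_\pm\|\ll1$. By the same estimate, $u$ agrees microlocally near $v^\pm(z)$, up to $O(h^{31})$, with the solution of the homogeneous equation \eqref{eq:firstorder} that is determined by $f_\pm$ near $z$. In particular \eqref{eq:energy} holds for $f_+$, if $a$ is supported near $v^+(z)$ and $a_0(z)\neq0$.

Suppose that the geodesic flow carries $v^+(z)$ to $v^\pm(z')$. Compose this solution operator with the propagator of $P$ and with the weighted trace. The result is a Fourier integral operator, associated with the Poincar\'e map $z\mapsto z'$, which carries $f_+$ to $f_\pm$ microlocally near $z'$, up to $O(h^{30})$. The Laplacian has zero subprincipal symbol, so principal symbols are transported as half-densities, up to Maslov factors. The weight $(1-\sigma^2)^{1/4}$ is the square root of the normal velocity, so the weighted trace gives the induced half-density on the section. The operator is therefore a quantization. Using a partition of unity, we obtain quantizations $U_1$ of $B$ and $V_1$ of $G$ with $f_-\approx U_1f_+$ on $B(\cA)$ and $f_+\approx V_1f_+$ on $G(D)$.

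Away from the two sheets $P$ is elliptic. Hence the traces of $u_+$ and $u_-$ add up to that of $u$, microlocally on our annulus and up to $O(h^{31})$. By \eqref{eq:hyp},
$$f_++f_-\approx0 ,$$
and so $f_+\approx-U_1f_+$.

Finally, the change of coordinates in Lemma~\ref{lem:coord} has the quantization
$$W:\ e_m\mapsto e\big(S(s,hm)/h\big)\,|\partial_s\partial_IS(s,hm)|^{1/2},$$
with a smooth cutoff in $hm$. The right side is periodic in $s$, because $S(s+1,I)=S(s,I)+I$. Take $f=W^{-1}f_+$, $U=-W^{-1}U_1W$ and $V=W^{-1}V_1W$, where $W^{-1}$ is a microlocal inverse.
\end{proof}

\subsection{A phase space measure}
Fix a real $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$, and define
\begin{equation}\label{eq:nu}
F(x,I)=h^{-1/4}\sum_m\widehat f(m)\,\chi\Big(\frac{I-hm}{\sqrt h}\Big)e_m(x),\qquad d\nu=|F|^2\,dx\,dI .
\end{equation}
The total mass of $\nu$ is $\|f\|^2\ll1$. We write $E^\rho$ for the $\rho$-neighborhood of a set $E\subset\TT\times\R$.

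\begin{lemma}\label{lem:nu}
Let $T=B$ and $E\subset\cA$, or let $T=G$ and $E\subset D$. Then, uniformly over Borel sets $E$,
$$\nu(E)\leq\nu\big((TE)^\rho\big)+O(h^{1/20}).$$
\end{lemma}

\begin{proof}
By mollifying the indicator function of $(TE)^{\rho/2}$, we find a function $a$ with
$$1_{TE}\leq a\leq1_{(TE)^\rho},\qquad|\partial^\alpha a|\ll_\alpha\rho^{-|\alpha|}.$$
The quadratic form $f\mapsto\int a\,d\nu$ is given by an operator whose symbol is the convolution of $a$ with a Schwartz function of integral one at scale $\sqrt h$. Hence
\begin{equation}\label{eq:wick}
\int a\,d\nu=\langle\Op(a)f,f\rangle+O(\sqrt h/\rho),
\end{equation}
and likewise for $a\circ T$. For $T=B$, Egorov's theorem gives $U^*\Op(a)U=\Op(a\circ T)+O(h/\rho^2)$, and for $T=G$ the same holds with $V$. By \eqref{eq:inv}, it follows that $\int a\circ T\,d\nu=\int a\,d\nu+O(h^{1/20})$.
\end{proof}

\section{The frequencies near the invariant circles}\label{sec:freq}

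In this section we show that $\nu$ gives little mass to the crossings at a polynomially small scale. Put
$$\delta_*=h^{1/100}.$$

\subsection{Quasimodes}
The following construction is that of Colin de Verdi\`ere \cite{CdV}.

\begin{lemma}\label{lem:quasi}
There is a smooth real function $\Phi_0(I)$, with $\Phi_0'-\omega$ flat on $K$, and there are smooth functions
$$b=1+\sum_{j=1}^{28}h^jb_j(x,I),\qquad\mu=\mu_0+\sum_{j=1}^{28}h^j\mu_j(I),$$
with $\mu_0$ a constant of modulus one, such that the functions $w_m=b(\cdot,hm)e_m$ satisfy
$$U^*w_m=e\big(\Phi_0(hm)/h\big)\mu(hm)\,w_m+O(h^{28})$$
uniformly for $hm\in K_{2\delta_*}$.
\end{lemma}

\begin{proof}
We write $\equiv$ for equality modulo functions which are flat on $\TT\times K$. The map $B^{-1}$ is exact, and it is close to the identity in the variables $(x,t)$. So it has a generating function $xI+R(x,I)$ with $R$ periodic in $x$:
$$B^{-1}(x+\partial_IR,I)=(x,I+\partial_xR).$$
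Put $\Phi_0=\int_\TT R\,dx$. By Lemma~\ref{lem:coord}(iii), $R\equiv\Phi_0$ and $\Phi_0'\equiv\omega$. Since $U^*$ is a quantization of $B^{-1}$, we have, for the appropriate additive constant in $R$,
$$U^*e_m=e\big(R(x,hm)/h\big)A(x,hm;h)\,e_m+O(h^\infty).$$
Here $A\sim\sum h^jA_j$, and $A_0=\mu_0|1+\partial_x\partial_IR|^{1/2}\equiv\mu_0$.

Expand $b$ in a Fourier series in $x$, apply this formula to each term, and use Taylor's theorem in $I$. The result is
$$U^*w_m=e\big(R(x,hm)/h\big)\sum_{j=0}^{28}h^jc_j(x,hm)\,e_m+O(h^{29}),$$
where $c_0\equiv\mu_0$ and
$$c_j\equiv\mu_0\,b_j(x+\omega(I),I)+(\text{terms determined by }b_1,\dots,b_{j-1}).$$
We want $c_j$ to be $\equiv$ the coefficient of $h^j$ in $\mu b$. For each $j\geq1$ in turn, this is an equation
$$b_j(x+\omega(I),I)-b_j(x,I)\equiv g(x,I)+\mu_j(I)/\mu_0$$
with a known smooth function $g$. Choose $\mu_j$ so that the right side has mean zero in $x$. Let $\eta$ be a smooth function which is $0$ near the origin and $1$ on $[1,\infty)$, and put
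$$b_j(x,I)=\sum_{k\neq0}\frac{\eta\big(\epsilon^{-2}|k|^{299}\,|e(k\omega(I))-1|\big)}{e(k\omega(I))-1}\,\widehat g(k,I)\,e_k(x).$$
Each $I$-derivative of the fraction grows polynomially in $k$, so $b_j$ is smooth. For each $k$ the numerator is $1$ near $K$, so the equation holds.

It remains to note that flat functions are $O(h^\infty)$ on $\TT\times K_{2\delta_*}$. This applies also to $R-\Phi_0$.
\end{proof}

\subsection{Sparseness of the frequencies}

\begin{proposition}\label{prop:sparse}
There is a set $\cM\subset\{m\in\Z:hm\in K_{2\delta_*}\}$ such that every interval of length $h^{2/5}$ contains at most $23$ points of $h\cM$, and
\begin{equation}\label{eq:sparse}
\sum_{hm\in K_{2\delta_*},\ m\notin\cM}|\widehat f(m)|^2\ll h^2 .
\end{equation}
\end{proposition}

\begin{proof}
For $hm\in K_{2\delta_*}$, pair the relation $f\approx Uf$ with $w_m$. By Lemma~\ref{lem:quasi},
$$\big|1-e(\Phi_0(hm)/h)\mu(hm)\big|\cdot|\langle f,w_m\rangle|\ll h^{28}.$$
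Let $\cM$ be the set of $m$ for which the first factor is at most $h^{23}$. For the other $m$ we have $\langle f,w_m\rangle\ll h^5$. The operator $e_m\mapsto w_m-e_m$ has norm $O(h)$, as one sees by expanding $b-1$ in a Fourier series. Thus $\sum_m|\langle f,w_m\rangle-\widehat f(m)|^2\ll h^2$, and \eqref{eq:sparse} follows.

Put $\Phi=\Phi_0+\frac h{2\pi}\arg\mu$, so that $\Phi=\Phi_0+O(h)$ in $C^{24}$. For $m\in\cM$ we have $\dist(\Phi(hm),h\Z)\ll h^{24}$. On $K$, the Wronskian $W_{3,8}(\Phi_0)$ agrees with $W_{3,8}(\int\omega)$. By \eqref{eq:W1} and compactness, $|W_{3,8}(\Phi)|\gg1$ on a fixed neighborhood of $K$. Now apply Proposition~\ref{prop:lattice}.
\end{proof}

\subsection{An upper bound at the crossings}

\begin{proposition}\label{prop:upper}
If $2\delta\leq\delta_*$, then $\nu(E_\delta)\ll h^{1/20}$.
\end{proposition}

\begin{proof}
Let $F_0$ be the part of the sum \eqref{eq:nu} with $m\in\cM$. By \eqref{eq:sparse}, the $L^2$-norm of $F-F_0$ on $\TT\times K_{\delta_*}$ is $O(h)$. For each $I$ the sum $F_0(\cdot,I)$ has at most $23$ nonzero terms, so that
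$$|F_0(x,I)|^2\leq23\int_\TT|F_0(x',I)|^2\,dx' .$$
It vanishes unless $\dist(I,h\cM)\leq\sqrt h$. Therefore every Borel set $E\subset\TT\times K_{\delta_*}$ satisfies
\begin{equation}\label{eq:slices}
\nu(E)\ll h^2+\sup_{\dist(I,h\cM)\leq\sqrt h}|\{x:(x,I)\in E\}| .
\end{equation}

Split $E_\delta=E'\cup E''$, where $E'$ consists of the points $z$ with $\dist(I(Gz),h\cM)\leq2\rho$. By \eqref{eq:W2}, the function $x\mapsto I(G(x,I))$ has derivative bounded away from zero on $D_I$. Hence the horizontal slices of $E'$ have measure
$$\ll\rho\,\#\cM\ll h^{9/20-2/5}=h^{1/20},$$
and \eqref{eq:slices} gives $\nu(E')\ll h^{1/20}$.

The set $(GE'')^\rho$ lies in $\TT\times K_{\delta_*}$, and the actions of its points are at distance at least $\rho>\sqrt h$ from $h\cM$. By \eqref{eq:slices} its mass is $O(h^2)$. Lemma~\ref{lem:nu} then gives $\nu(E'')\ll h^{1/20}$.
\end{proof}

\section{Leaving the resonant zones: Proof of the theorems}\label{sec:proof}

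\subsection{Proof of Theorem~\ref{thm:general}}
Set
$$\mathfrak m(\delta)=\nu(\TT\times K_\delta).$$
Fix a small $\delta_0$, independent of $h$, such that for $\delta\leq\delta_0$ Proposition~\ref{prop:orbit} holds and
\begin{equation}\label{eq:close}
|B(x,I)-(x+\omega(I),I)|\leq\delta^{10}\qquad\text{for } I\in K_{2\delta}.
\end{equation}
The latter is possible by Lemma~\ref{lem:coord}(iii).

\begin{lemma}\label{lem:step}
If $\delta_0$ is small enough, then for $h^{1/40}\leq\delta\leq\delta_0$,
$$\frac\ell4\,\mathfrak m(\delta)\leq\nu(E_\delta)+O(h^{1/40}),\qquad\nu(E_\delta)\leq\mathfrak m(\delta^2)+O(h^{1/20}).$$
\end{lemma}

\begin{proof}
Note that $\rho\leq\delta^{10}$. The second inequality follows from Lemma~\ref{lem:nu}, since $(GE_\delta)^\rho\subset\TT\times K_{\delta^2}$.

For the first, let $L=\lfloor1/\delta\rfloor$. For $0\leq j<L$, let $Z_j$ be the set of $(x,I)\in\TT\times K_\delta$ such that $E_\delta$ contains the disc of radius $\delta^3$ around $(x+j\omega(I),I)$. By Proposition~\ref{prop:orbit},
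\begin{equation}\label{eq:average}
\frac1L\sum_{j<L}\nu(Z_j)\geq\frac\ell4\,\mathfrak m(\delta).
\end{equation}

Consider any sequence $z_0,z_1,\dots$ with $z_0=(x,I)\in\TT\times K_\delta$ and $|z_{i+1}-Bz_i|\leq\rho$. By \eqref{eq:close} and induction, for $i\leq L$ we have
$$|I(z_i)-I|\leq2i\delta^{10},\qquad|z_i-(x+i\omega(I),I)|\ll i^2\delta^{10}\leq\delta^8 .$$
So if we start from $Z_j$ and apply $j$ times the operation $E\mapsto(BE)^\rho$, we stay in $\cA$ and end inside $E_\delta$. By Lemma~\ref{lem:nu},
$$\nu(Z_j)\leq\nu(E_\delta)+O(Lh^{1/20})=\nu(E_\delta)+O(h^{1/40}).$$
Inserting this in \eqref{eq:average} gives the claim.
\end{proof}

Let $\delta_k=\delta_0^{2^k}$, and let $N$ be the last index with $\delta_N\geq h^{1/40}$. Then $N\ll\log\log(1/h)$ and $\delta_N<h^{1/80}$. In particular $2\delta_N\leq\delta_*$ for small $h$. Applying Lemma~\ref{lem:step} to $\delta_0,\dots,\delta_N$, and then Proposition~\ref{prop:upper}, we obtain
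$$\Big(\frac\ell4\Big)^{N+1}\mathfrak m(\delta_0)\leq\nu(E_{\delta_N})+O(h^{1/40})\ll h^{1/40}.$$
The factor $(4/\ell)^{N+1}$ is bounded by a power of $\log(1/h)$. Therefore
$$\mathfrak m(\delta_0)\ll h^{1/50}.$$

The set $\TT\times K_{\delta_0}$ does not depend on $h$, and it has nonempty interior. Choose a nonzero smooth function $a_0$ supported in it. By \eqref{eq:wick},
$$\|\Op(a_0)f\|^2=\int|a_0|^2\,d\nu+O(h^{1/20})\ll h^{1/50}.$$
Now \eqref{eq:energy} gives $\|\Op(a)u\|\ll h^{1/100}$. \qed

\subsection{Existence of a bitangent}

\begin{lemma}\label{lem:bitangent}
If the geodesic flow $g_r$ of $M$ is Anosov, then $\Sigma$ has a transversal bitangent.
\end{lemma}

\begin{proof}
An Anosov surface has no conjugate points, and the vertical direction is transverse to the weak stable and weak unstable foliations \cite{Kli,Pat}. So any bitangent will do.

Let $\Gamma=\{\gamma'(s)\}$, a curve in the unit tangent bundle. Its tangent vector is the generator of the flow plus $\kappa$ times a unit vertical vector. Hence $\Gamma$ is transverse to both weak foliations, and the surface $\mathcal Y$ swept out by $\Gamma$ in a short time is transverse to the strong stable direction.

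The flow is transitive, and its weak stable leaves are dense. Thus $\Gamma$ meets the weak stable leaf of a dense forward orbit, and so it contains a vector $v$ whose forward orbit is dense. Choose $r_k\to\infty$ with $g_{r_k}v\to v$. By the inclination lemma, the surfaces $g_{r_k}\mathcal Y$ contain discs around $g_{r_k}v$ which converge in $C^1$ to a disc around $v$ in its weak unstable leaf. That disc meets $\Gamma$ transversally. Hence $g_{r_k}\mathcal Y$ meets $\Gamma$ for large $k$, and this gives a bitangent.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:nodal} and~\ref{thm:main}}
We use the following result.

\begin{theorem}[Dyatlov, Jin and Nonnenmacher \cite{DJN}]\label{thm:DJN}
Let $M$ be a compact connected surface with Anosov geodesic flow, and let $a\in C_c^\infty(T^*M)$ be not identically zero on the unit cosphere bundle. Then for large $\lambda$ and all $u\in C^\infty(M)$,
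$$\|u\|\ll\|\Op(a)u\|+\frac{\log\lambda}{\lambda}\,\|(\Delta+\lambda^2)u\| .$$
\end{theorem}

Suppose that \eqref{eq:main} fails for arbitrarily large $\lambda$. After normalization, the offending functions satisfy \eqref{eq:hyp}. By Lemma~\ref{lem:bitangent} and Theorem~\ref{thm:general}, $\|\Op(a)u\|\to0$ for a fixed symbol $a$ as in Theorem~\ref{thm:DJN}. That theorem then gives $\|u\|\to0$, whereas $\|u\|=1$. This proves Theorem~\ref{thm:main}. Theorem~\ref{thm:nodal} follows, since the eigenfunctions with $\lambda<\lambda_\Sigma$ span a space of finite dimension. \qed

\end{document}
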